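\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\im}{\operatorname{Im}}

\title{Deformation spaces of Kleinian groups have fractal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a compact hyperbolizable $3$-manifold with a boundary component of genus at least two, and let $D$ be the complex dimension of its deformation space $AH(N)$. We show that the boundary of $AH(N)$ has Hausdorff dimension strictly greater than $2D-1$, by an amount that does not depend on $N$. The corresponding bound holds for every open subset of the boundary of every Bers slice of a closed surface. The proof iterates Dehn filling in holomorphic charts whose size is controlled by the work of Hodgson and Kerckhoff.
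\end{abstract}

\section{Introduction}

For a compact, orientable, hyperbolizable $3$-manifold $N$, the space $AH(N)$ consists of the conjugacy classes of discrete, faithful representations of $\pi_1(N)$ in $PSL(2,\C)$. It is a closed subset of the variety $X(N)$ of characters that are parabolic on the boundary tori. Its interior is a complex manifold of dimension $D=\frac32|\chi(\partial N)|$, described by Teichm\"uller theory. This paper concerns the size of its boundary $\partial AH(N)$.

The boundary is known to be topologically complicated. Components of the interior can bump \cite{AC} and self-bump \cite{McE}. Bromberg \cite{B3} proved that the space of punctured torus groups is not locally connected, and Magid \cite{Magid} proved the same for $AH(S\times I)$ when $S$ is closed. These phenomena occur at groups with extra parabolics, which lie on countably many complex hypersurfaces. Indeed, for incompressible boundary, Brock, Bromberg, Canary and Minsky \cite{BBCM} showed that $AH(N)$ is locally connected at all other points. These results leave open how rough the bulk of the boundary is.

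Computer pictures of one-dimensional slices suggest that it is a fractal. Canary includes this question among the problems at the end of his survey \cite{survey}, and suggests that boundaries of punctured torus slices have Hausdorff dimension strictly between $1$ and $2$. Miyachi \cite{Miyachi} proved that these boundaries are cusp-shaped at a dense set of points. For the Mandelbrot set, the dimension of the boundary was determined by Shishikura \cite{Shi}. We prove that $\partial AH(N)$ is a fractal for every $N$ that has deformations, with a uniform bound.

\begin{thm}\label{main}
There is a universal constant $\sigma>1$ such that, whenever $N$ has a boundary component of genus at least two,
\[
\dim_H \partial AH(N)\ \geq\ 2D-2+\sigma .
\]
\end{thm}

The topological dimension of $\partial AH(N)$ is at most $2D-1$. The theorem applies to quasi-Fuchsian space and Schottky space in every genus, and to acylindrical manifolds. For Bers slices we obtain a local statement with the same constant.

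\begin{thm}\label{bers}
Every nonempty open subset of the boundary of a Bers slice of a closed surface of genus $g\geq2$ has Hausdorff dimension at least $6g-8+\sigma$.
\end{thm}

We do not compute $\sigma$, and we prove no upper bound on the dimension.

The difficulty in higher dimensions is that the mapping class group does not act conformally on the character variety, so counting small pieces of the boundary gives no lower bound on Hausdorff dimension. We show instead that \emph{every} complex line in an open family of parallel lines meets the boundary in a set of dimension at least $\sigma$.

Here is an outline. We start with a manifold in which a pants decomposition of one boundary component $S$ is parabolic. Its convex core has geodesic thrice-punctured spheres in its boundary. To two of these we attach a \emph{block}, the convex core of a maximally cusped four-punctured sphere group, and we Dehn fill the rank-$2$ cusp that this creates. The result is a manifold of the same kind as before. Such fillings go back to Kerckhoff and Thurston \cite{KT}, and underlie the local models of Bromberg and Magid. Sections \ref{background} and \ref{filling} contain the background.

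In Section \ref{blocks} we show that all blocks have holomorphic deformation charts of one fixed size. This is a uniform version of Miyachi's theorem for the Maskit slice. It yields a finite set of blocks which, used repeatedly in one four-holed sphere of $S$, branch at a rate corresponding to dimension greater than $\sigma$. Section \ref{charts} describes the effect of one attachment on a chart of the deformation space.

On a given line, the attachments cannot continue forever in one four-holed sphere. If a neighboring curve has length about $1/L$, there is room for about $L$ of them, after which we must move to another four-holed sphere. In Section \ref{lines} we show that this move can be made on every line, at the cost of a contraction by $e^{-C\log^2L}$. The preceding attachments gain a factor $e^{cL}$, so the cost is negligible when $L$ is large. This is why $\sigma$ does not depend on the genus. The theorems are deduced in Section \ref{proofs}.

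\section{Background on Deformation Spaces}\label{background}

We write $\D_r=\{|w|<r\}$. If a loop $\gamma$ has nearly parabolic holonomy, $u(\gamma)$ denotes the square of its complex length. Thus $\operatorname{tr}^2\gamma=4\cosh^2(\sqrt{u}/2)$, and $u(\gamma)$ is a holomorphic function of the representation.

\subsection{Cusps and Coordinates}

Fix a component $S$ of $\partial N$ of genus $g\geq2$ and put $d=3g-3$. Fix marked conformal structures $Y$ on the other non-toroidal components, if there are any. Let $P=\{\gamma_1,\dots,\gamma_d\}$ be a pants decomposition of $S$. A \emph{cusp along $P$} is a geometrically finite uniformization of $N$ whose rank-$1$ cusps are exactly the curves of $P$, and whose conformal boundary away from $S$ is $Y$. By Thurston's hyperbolization theorem it exists whenever $P$, together with the boundary tori, is a paring locus. There are such $P$ in every mapping class group orbit. The pants of $P$ appear in the boundary of the convex core as totally geodesic thrice-punctured spheres.

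Let $Z_Y\subset X(N)$ consist of the characters whose restrictions to the other non-toroidal boundary components are holonomies of projective structures on $Y$. When $N=S\times I$, this is the space of quadratic differentials containing the Bers slice based at $Y$.

\begin{lem}\label{coordinates}
Near a cusp $\rho_0$ along $P$, the variety $X(N)$ has holomorphic coordinates $(u(\gamma_1),\dots,u(\gamma_d),Y)$ in which the sets $Z_Y$ are the level sets of the last coordinate.
\end{lem}

\begin{proof}
The variety is smooth of dimension $D$ at $\rho_0$, and the common kernel of the $du(\gamma_j)$ is the tangent space to the quasiconformal deformation space \cite[Section 8.8]{Kap}. By Hejhal's theorem \cite{Hejhal}, each nearby $\rho$ determines projective structures close to those of $\rho_0$ on the other boundary components, and hence conformal structures $Y(\rho)$. On the quasiconformal deformation space this is the Ahlfors--Bers coordinate. So our map has injective differential. The last assertion holds because holonomy properly embeds the projective structures on a fixed Riemann surface \cite{GKM}.
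\end{proof}

For the same reason, if the entire conformal boundary of a geometrically finite group consists of thrice-punctured spheres, the functions $u$ of its rank-$1$ cusps are local coordinates.

\subsection{Shapes of Annuli}

Representations of a pair of pants near the thrice-punctured sphere group are parameterized by the three boundary values of $u$. Fix a small polydisc of these parameters and call the corresponding representations \emph{standard}.

Let $\gamma,\alpha,\beta$ be boundary loops with $\gamma\alpha\beta=1$. There is a unique involution conjugating both $\gamma$ and $\alpha$ to their inverses. For the thrice-punctured sphere group its fixed points are those of $\gamma$ and $\alpha$. The holomorphic continuation of the second to the standard representations is called a \emph{marker} for $\gamma$. It is not fixed by $\gamma$. Write $\gamma^\tau=\exp(\tau\log\gamma)$ for $\tau\in\C$. The involutions associated with $\alpha$ and $\beta$ have product $\gamma^{\pm1}$, so different choices of marker differ by $\gamma^\tau$ with $\tau\in\frac12\mathbb Z$.

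Suppose two standard pants groups share the element $\gamma$. Their \emph{shape} is the number $\tau$ for which $\gamma^\tau$ takes the first marker to the second. It is unique when $\gamma$ is parabolic. In general it is defined modulo the period $\omega$, where
\[
u(\gamma)=-4\pi^2/\omega^2,
\]
and has local holomorphic branches. The two pants groups and the shape determine the representation of the amalgam up to conjugacy, and every $\tau\in\C$ occurs.

In particular, a rank-$1$ cusp of a convex core lying between two geodesic pants has a shape. We order the pants so that it has positive imaginary part, and continue it holomorphically to nearby representations. If convex cores are glued along pants, the shapes of consecutive cusp annuli add. If the annuli close up to a torus, their sum is the usual shape of the rank-$2$ cusp.

\begin{lem}\label{height}
The shape $\tau$ of a cusp annulus between two geodesic pants satisfies $\im\tau\geq\frac14$. If the two pants groups generate a group with a parabolic that is not conjugate into either of them, then $\im\tau\leq\frac12$.
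\end{lem}

\begin{proof}
Normalize $\gamma(z)=z+1$. The pants groups preserve the lines $\im z=0$ and $\im z=\im\tau$, and their largest isometric circles have radius $\frac14$. The lower half-plane is a component of the domain of discontinuity. The second group maps it to a different component, a disk of diameter $1/(16\im\tau)$ lying between the lines. This gives the first inequality. If $\im\tau>\frac12$, Klein--Maskit combination applies along the middle line and produces no new parabolics.
\end{proof}

\subsection{Four-Punctured Sphere Groups}

Let $W$ be a four-holed sphere. Its non-peripheral simple curves are labeled by slopes in $\Q\cup\{\infty\}$. The pure mapping class group carries $\infty$ to exactly the slopes with even denominator.

A Kleinian surface group of type $W$ with parabolic boundary is normal of index four in a group of type $(2,2,2,\infty)$, which also contains a punctured torus group \cite[Chapter 2]{ASWY}. The quotient permutes the four punctures transitively and preserves each slope. Complex lengths of slopes on $W$ are twice those on the torus. Hence Minsky's results \cite{Minsky} apply to $W$.

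For $z$ in the Teichm\"uller space $\HH$ of $W$, consider the group with end invariants $(\infty,z)$. Let $f(z)$ be the shape of its cusp of slope $\infty$. This is the Maskit embedding. The function $f$ is univalent, $f(z+2)=f(z)\pm1$, and the groups depend continuously on $z\in\HH\cup\R$ \cite[Theorem B]{Minsky}.

For $s=p/q$ put $\zeta_s(z)=-1/(q^2(z-s))$, and put $\zeta_\infty(z)=z$. Minsky's Pivot Theorem \cite[Theorem 4.1]{Minsky} says the following about a group with end invariants $\nu_\pm$. Every sufficiently short slope belongs to the pivot sequence, which is the continued fraction path from $\nu_-$ to $\nu_+$. For a pivot $s$, the quantity $2\pi i$ divided by its complex length is at uniformly bounded hyperbolic distance from $\zeta_s(\nu_+)-\overline{\zeta_s(\nu_-)}+i$.

\begin{lem}\label{pivot}
There are universal constants $y_0$ and $\eta_1>0$ with these properties.

$(i)$ In the group $(\infty,z)$, if $\im\zeta_s(z)\geq y_0$ then $|u(s)|\asymp|\zeta_s(z)|^{-2}$.

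$(ii)$ Let $s,s'\in[0,2]$ be distinct, with denominators within a factor $2$ of each other. If $s$ is parabolic in a Kleinian surface group of type $W$, then $|u(\infty)|$ and $|u(s')|$ are not both less than $\eta_1$.
\end{lem}

\begin{proof}
Part $(i)$ is immediate. In $(ii)$, $s$ is an end invariant. If the other two slopes are short, one of them, $\alpha$, lies between $s$ and the other, $\alpha'$, in the pivot sequence. Then
\[
\bigl|\zeta_\alpha(\nu_+)-\overline{\zeta_\alpha(\nu_-)}\bigr|\leq|\zeta_\alpha(s)-\zeta_\alpha(\alpha')|+O(1).
\]
The first term on the right is $|s-s'|\leq2$ if $\alpha=\infty$. It is $1/(q'^2|s-s'|)\leq q/q'\leq2$ if $\alpha=s'$. So the complex length of $\alpha$ is bounded away from zero.
\end{proof}

\section{Dehn Filling}\label{filling}

We use Magid's filling theorem \cite[Theorem 1.2]{Magid}, which builds on \cite{HK2,B2}, together with the path constructed in its proof.

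\begin{thm}[Magid]\label{magid}
There is a universal $K$ with the following property. Let $M$ be geometrically finite without rank-$1$ cusps. Suppose it has a rank-$2$ cusp generated by $\gamma(z)=z+1$ and $\beta(z)=z+\omega$, where $|\omega|\geq K$. Then $M$ is joined to its $\beta$-filling by a continuous path of cone-manifolds with cone angle $\alpha\in[0,2\pi]$. Along the path the conformal boundary is fixed, the other cusps remain complete, and $|u(\gamma)|\leq K^2/|\omega|^2$.
\end{thm}

In Magid's notation, both $L^2$ and $|A^2|$ are at least $|\omega|$. The estimates for intermediate cone angles are in the proofs of Lemmas 4.5 and 4.11 of \cite{Magid}.

Next let $M$ have finite volume, and choose two of its cusps. In a deformation, let $\lambda_i$ and $\tau_i\lambda_i$ be the complex lengths of a positively oriented basis of the $i$th cusp group. Here $\im\tau_i>0$, and the \emph{visual area} of this end is $|\lambda_i|^2\im\tau_i$. Let $\mathcal U$ be the closed ball of generalized Dehn surgery coefficients $(c_1,c_2)$ whose normalized lengths satisfy $\hat L(c_1)^{-2}+\hat L(c_2)^{-2}\leq 1/64$. A complete cusp has coefficient $\infty$ and counts as a tube of infinite radius. The following is proved in Section 5 of \cite{HK3}; see Theorems 1.2, 1.4 and 5.12 there.

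\begin{thm}[Hodgson--Kerckhoff]\label{hk}
The complete structure belongs to a continuous family of hyperbolic structures with coefficients in $\mathcal U$, complete at the other cusps. The coefficients locally parameterize the complex manifold of such structures. On $\partial\mathcal U$, the total visual area is at least a universal constant $A_0>0$.
\end{thm}

We need this in terms of the holomorphic parameters $u_i=\lambda_i^2$ of Thurston and Neumann--Zagier \cite{NZ}.

\begin{lem}\label{bidisc}
For each $\epsilon>0$ there is $r>0$ with the following property. If the complete shapes satisfy $\im\tau_i^0\leq1$, then the germ of deformations parameterized by $(u_1,u_2)$ extends holomorphically to $\D_r^2$. On this bidisc the shape of every cusp of $M$ stays within hyperbolic distance $\epsilon$ of its initial value.
\end{lem}

\begin{proof}
On $\mathcal U$ define holomorphic functions
\[
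a_i=\frac{\lambda_i(\tau_i-\overline{\tau_i^0})}{2\sqrt{\im\tau_i^0}},\qquad
z_i=\frac{\tau_i-\tau_i^0}{\tau_i-\overline{\tau_i^0}}.
\]
The $i$th visual area is $|a_i|^2(1-|z_i|^2)$, so $|a|^2\geq A_0$ on $\partial\mathcal U$. Hence $a=(a_1,a_2)$ is proper over the ball of radius $\sqrt{A_0}$. Its only zero is the complete structure, where it is a local biholomorphism. It therefore has degree one, and is a coordinate on this ball.

All cusp shapes map the ball holomorphically to $\HH$, so the Schwarz lemma controls them on a smaller ball. Moreover $a_i(1-z_i)=\sqrt{-1}\,\lambda_i\sqrt{\im\tau_i^0}$, with $|z_i|<1$ and $z_i(0)=0$. By Cauchy's estimates, $(\lambda_1,\lambda_2)$ is a coordinate on a bidisc of uniform size. The characters and shapes are even in each $\lambda_i$, so they are functions of $(u_1,u_2)$.
\end{proof}

\section{Blocks and the Maskit Slice}\label{blocks}

\subsection{Uniform Charts}

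For $s\in\Q$, the \emph{block} $s$ is the convex core of the group of type $W$ with end invariants $(\infty,s)$. It has two geodesic pants on the bottom and two on the top. It has six cusp annuli: one on the bottom, one on the top, and four on the sides. Let $u_-$, $u_+$ and $v\in\C^4$ be their $u$-coordinates, and let $T_s$, $T_s'$ and $H_s^1,\dots,H_s^4$ be their shapes. We use the same bottom markers for all $s$, so that $T_s(0)=f(s)$. By Lemma \ref{height}, $\im T_s(0)$ and $\im T'_s(0)$ lie in $[\frac14,\frac12]$. Write $\partial_\pm=\partial/\partial u_\pm$.

\begin{prop}\label{uniform}
There is a universal $\eta\in(0,1)$ such that, for every $s\in\Q$, the germ of deformations of the block extends to a holomorphic family $\rho_s(u_-,u_+,v)$ on a neighborhood of $\{|u_\pm|\leq2\eta,\ v=0\}$. Its four pants are standard, its six shapes are holomorphic, and:

$(i)$ $|T_s-T_s(0)|<\frac18$, $|T_s'-T_s'(0)|<\frac18$ and $\im H_s^k>\frac18$;

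$(ii)$ $T_s$ is injective as a function of $u_+$;

$(iii)$ on $v=0$, the four functions $H_s^k$ differ by real constants.
\end{prop}

\begin{proof}
Attach a copy of the block $0$ to the bottom of the block $s$ and another to its top, and double the result along its boundary. This gives a finite volume manifold. Two of its cusps have shapes $T_s+T_0'$ and $T_s'+T_0$, and we apply Lemma \ref{bidisc} to these.

Near the complete structure, the deformation restricts to $\rho_s(u_-,u_+,0)$ on our block. It restricts to $\rho_0(0,u_-,0)$ and $\rho_0(u_+,0,0)$ on the two attached blocks, and is constant on the mirror half. The attached blocks do not depend on $s$. Subtracting their shapes from the cusp shapes therefore extends the six shapes to a uniform bidisc, and gives the first two estimates in $(i)$. The cusp containing the $k$th side annulus has a shape whose imaginary part is at most $C\im H_s^k(0)$, since $\im H_s^k(0)\geq\frac14$. Taking $\epsilon$ small gives the third estimate. The pants are standard by analytic continuation.

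The numbers $(u_-,v,T_s)$ determine the representation, and hence $u_+$. This proves $(ii)$. They are also local coordinates on the character variety of $W$. On $v=0$ we have just expressed $T_s$ as a holomorphic function of $(u_-,u_+)$, so $\partial u_+/\partial T_s\neq0$ there. The implicit function theorem extends the family, and with it the shapes, to small $v$.

Finally, near the origin the representations with $v=0$ extend to the $(2,2,2,\infty)$ group. The resulting symmetry permutes the side annuli, which gives $(iii)$.
\end{proof}

The size of the neighborhood in the variable $v$ is allowed to depend on $s$.

\subsection{The Sizes of Cusps}

Put $r_s=|\partial_+T_s(0)|$. This measures the size of the cusp $f(s)$ in the boundary of the Maskit slice. Call a finite set $F\subset[0,2]\cap\Q$ \emph{admissible} if its denominators are even and within a factor $2$ of each other. Put $r(F)=\min_{s\in F}r_s$.

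The next proposition is an instance of the principle that wiggling at many scales raises dimension \cite{BJ}.

\begin{prop}\label{sizes}
There is $\sigma_0>1$ such that $\#F\cdot r(F)^{\sigma_0}$ is unbounded over admissible sets $F$.
\end{prop}

\begin{proof}
All constants in this proof are universal. Write $z=x+iy$ and $s=p/q$. By Lemma \ref{pivot}$(i)$, after increasing $y_0$ we may assume that $y_0>2$ and that $|u(s)|\leq\eta$ on the horoball $\im\zeta_s\geq y_0$. We have $f(z)=T_s(0,u(s),0)$ for $z$ close to $s$, and hence on the whole horoball. Proposition \ref{uniform}$(ii)$ and Koebe's distortion theorem give
\begin{equation}\label{cuspshape}
|f(z)-f(s)|\asymp r_s|\zeta_s(z)|^{-2}\qquad\text{for }\im\zeta_s(z)\geq y_0.
\end{equation}

We draw two consequences. First, Cauchy's estimate and Koebe's theorem for $f$ give
\begin{equation}\label{upper}
y|f'(z)|\leq Cr_s|\zeta_s(z)|^{-2}\qquad\text{for }\im\zeta_s(z)\geq\tfrac12 .
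\end{equation}
Second, the functions $G_s(\xi)=(f(s+\xi/q^2)-f(s))/r_s$ are univalent on a fixed disk tangent to $\R$ at $0$, and $|G_s(\xi)|\asymp|\xi|^2$. They lie in a compact family of univalent functions containing no affine function. Let $B_s$ be the hyperbolic ball of radius $\frac12$ about $\zeta_s^{-1}(2iy_0)$. Since $\Delta|G'|=|G''|^2/|G'|$, compactness gives
\begin{equation}\label{lower}
\iint_{B_s}y\,\Delta|f'|\,dx\,dy\geq cr_s .
\end{equation}
It also gives $y|f'|\asymp r_s$ at the point $s+i/q^2$.

For $0<\beta<1$ set
\[
I(y)=\int_0^2|f'(x+iy)|\,dx,\quad J(\beta)=\int_0^{1/2}I(y)y^{\beta-1}dy,\quad \Sigma(\beta)=\sum_{s\in[0,2)}r_sq^{-2\beta}.
\]
The horoballs in (\ref{upper}) cover the strip $y<\frac12$. On each of them $y\leq2q^{-2}$, and $|\zeta_s|^{-2}$ is integrable for hyperbolic area. Thus $J(\beta)\leq C\Sigma(\beta)$.

Suppose that $\Sigma(\beta)<\infty$ for every $\beta$. Then $\liminf_{y\to0}I(y)y^\beta=0$, and $|I'|\leq CI/y$ by Koebe's theorem. The balls $B_s$ are disjoint, and $I''=\int_0^2\Delta|f'|\,dx$ by periodicity. So (\ref{lower}) and two integrations by parts yield
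\[
c\,\Sigma(\beta)\leq\int_0^{1/2}I''y^{1+\beta}dy\leq C+\beta(1+\beta)J(\beta)\leq C+C\beta\,\Sigma(\beta).
\]
Hence $\Sigma(\beta)$ and $J(\beta)$ stay bounded as $\beta\to0$. This is impossible, because $I\geq1$.

So $\Sigma(\beta)=\infty$ for some $\beta>0$. A slope with odd denominator $q$ has a Farey neighbor with even denominator in $(q,3q]$. The corresponding points $s+i/q^2$ are a bounded distance apart, so the two values of $r_s$ are comparable and the assignment is boundedly many-to-one. The sum over even denominators therefore also diverges.

It follows that for arbitrarily large $Q$, the sum of $r_s$ over $s\in[0,2)$ with even $q\in[Q,2Q)$ exceeds $Q^{3\beta/2}$. The terms with $r_s<Q^{-4}$ are negligible. The others are bounded above and fall into $O(\log Q)$ dyadic classes. One class is an admissible $F$ with $\#F\cdot r(F)\geq Q^\beta$ and $r(F)\geq Q^{-4}$. Take $\sigma_0=1+\beta/8$.
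\end{proof}

Fix $\sigma\in(1,\sigma_0)$. This is the constant of Theorem \ref{main}. The function $\partial_+T_s(u_-,0,0)$ is uniformly bounded and does not vanish on $\D_{2\eta}$. Apply Harnack's inequality to $\log(C/|\partial_+T_s|)$, and then Koebe's theorem in $u_+$. This gives universal constants $c,\eta_1>0$ such that
\begin{equation}\label{harnack}
|\partial_+T_s(u_-,u_+,0)|\geq c\,r_s^{\sigma_0/\sigma}\qquad(|u_-|\leq\eta_1,\ |u_+|\leq\eta).
\end{equation}
We take $\eta_1\leq\eta$ small enough that Lemma \ref{pivot} also holds, and put $\kappa=\eta_1/100$.

\subsection{Two Steering Blocks}

\begin{lem}\label{directions}
For $s\in\{\frac12,\frac14\}$, the derivatives $\partial_-H_s^k(0)$ and $\partial_+H_s^k(0)$ have a common value $c_s$. The numbers $c_{1/2}$ and $c_{1/4}$ are linearly independent over $\R$.
\end{lem}

\begin{proof}
Set $v=0$ and pass to the punctured torus. Let $y$ be the trace of slope $0$, and $w_n$ the trace of slope $1/n$. With suitable signs,
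\[
w_{n+1}+w_{n-1}=yw_n,\qquad y^2+w_n^2+w_{n+1}^2=yw_nw_{n+1}.
\]
Normalize a peripheral element of $W$ to be $z+1$. Its marker in the pants cut off by a given slope is the other endpoint of the arc of that slope. Differences of these endpoints are J\o rgensen's complex probabilities \cite[Chapter 2]{ASWY}. Relative to slope $0$, the marker for slope $1/n$ is at $w_{n+1}/(yw_n)$. Hence, for $s=1/q$, up to sign and an additive constant the side shape is
\[
\xi=\frac{w_{q-1}}{yw_q}+\frac{w_1}{yw_0}.
\]

The reversal $w_n\mapsto w_{q-n}$ preserves $\xi$ and exchanges $u_-$ and $u_+$. Near the block, $u_-=u_+$ implies $w_q=\pm w_0$. Since slope $0$ is loxodromic, the recurrence then gives $w_{q-n}=\pm w_n$ for all $n$. The minus sign would force $w_{q/2}=0$, which is impossible. So the reversal fixes the diagonal $u_-=u_+$, and the two partial derivatives agree.

On the diagonal the equations give $w_{q/2}^2=4y^2/(y^2-4)$, and then
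\[
q=2:\quad \xi=\frac4{y^2},\quad w_0^2=\frac4{\xi(1-\xi)};\qquad
q=4:\quad \xi=\frac2{y^2-2},\quad w_0^2=\frac{4(1+\xi)}{\xi^2(1-\xi)}.
\]
Since $w_0^2=4+u_-/4+O(u_-^2)$, the number $1/c_s$ is a nonzero real multiple of $d\log(w_0^2)/d\xi$ at $w_0^2=4$.

For $q=2$ this derivative is $2\xi-1=\pm i\sqrt3$. For $q=4$ it is
\[
\frac{2(\xi^2+\xi-1)}{\xi(1-\xi^2)},\qquad\text{where }\xi^3-\xi^2+\xi+1=0 .
\]
The cubic is irreducible, and $\xi$ is not real by Lemma \ref{height}. So this is a nonzero element of a complex cubic field. If it were purely imaginary, its real conjugate would equal its trace, and it would be rational, which is absurd.
\end{proof}

\section{Constructing Charts on the Deformation Space}\label{charts}

Fix a cusp $\rho_0$ along a pants decomposition $P$ in which each $\gamma_i$ lies between two different pants. Their union along $\gamma_i$ is a four-holed sphere $W_i$, which we identify with $W$ so that $\gamma_i$ has slope $\infty$. Let $m_{ij}\in\{0,1,2\}$ be the number of boundary components of $W_i$ that are copies of $\gamma_j$. We call $i$ and $j$ \emph{adjacent} if $m_{ij}>0$.

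Let $Z$ be a small coordinate neighborhood of $\rho_0$ in $Z_Y$. If $N$ is the genus two handlebody, we choose $P$ so that each of its curves meets every meridian. Then $\rho_0$ is primitive stable \cite{JKOL}. This is an open condition \cite{MinskyOut}, so we may assume that no primitive element is parabolic anywhere in $Z$.

\begin{lem}\label{injective}
If $h$ is a homeomorphism of $S$ and $Z$ contains a cusp along $hP$, then each $h(W_i)$ is $\pi_1$-injective in $N$.
\end{lem}

\begin{proof}
Otherwise, by the loop theorem, $h(W_i)$ compresses to two annuli with boundary in the paring locus. Each is parallel into the paring locus. So $N$ is a boundary sum of two solid tori whose longitudes are parabolic, and we have excluded this.
\end{proof}

The identifications $W_i\cong W$ give markers on both sides of each $\gamma_i$, and we transport them by homeomorphisms. For each $s$ with even denominator, choose a pure mapping class $\phi_{i,s}$ of $W_i$ taking $\infty$ to $s$. These choices fix the additive constants in the shapes of the blocks.

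\begin{defn}
A \emph{chart} consists of a homeomorphism $h$ of $S$, a polydisc $\Delta\subset\C^d$ centered at $0$, and a holomorphic map $\rho:\Delta\to Z$ such that:
\begin{enumerate}
\item in $\rho(u)$ the pants of $hP$ are standard and $u(h\gamma_j)=u_j$;
\item the \emph{center} $\rho(0)$ is a cusp along $hP$;
\item the shapes of its cusp annuli extend to holomorphic functions $b_j:\Delta\to\HH$.
\end{enumerate}
\end{defn}

By (1), a chart is an open embedding. Fix an admissible set $F$, to be specified in Section \ref{lines}. From now on we use only blocks in $F\cup\{\frac12,\frac14\}$. Choose $\eta_2<\eta$ so that Proposition \ref{uniform} holds for these blocks when $v\in\D_{\eta_2}^4$, and so that Lemma \ref{coordinates} gives an \emph{initial chart} on $\D_{\eta_2}^d$ with center $\rho_0$.

Let $\Delta_i$ be the polydisc with $i$th radius $\eta$ and all other radii $\eta_2$. For a chart on $\Delta_i$, we call the index $i$ \emph{active} and the others \emph{passive}. Write $\hat u=(u_j)_{j\neq i}$. The boundary values $v$ for $W_i$ are among the entries of $\hat u$. Let $H_{s,j}$ be the sum of the $m_{ij}$ side shapes belonging to $\gamma_j$.

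\begin{prop}\label{step}
Let $\rho$ be a chart whose $i$th radius is $r\in\{\eta,\eta_2\}$ and whose other radii are $\eta_2$. Let $s$ be a block and $n$ an integer. Suppose that
\[
\Omega(u_i,w,\hat u)=n+b_i(u_i,\hat u)+T_s(u_i,w,v)
\]
has modulus at least $(2K+10)/\sqrt r$ throughout the chart, for all $|w|<\eta$. Then the equation
\begin{equation}\label{gluing}
u_i=-4\pi^2/\Omega(u_i,w,\hat u)^2
\end{equation}
has a unique solution $u_i=\Psi(w,\hat u)$, and $|\Psi|<r/2$. The map $\rho'(w,\hat u)=\rho(\Psi(w,\hat u),\hat u)$ is a chart on $\Delta_i$, with shapes
\begin{equation}\label{newshapes}
b_i'=T_s'(\Psi,w,v),\qquad b_j'=b_j(\Psi,\hat u)+H_{s,j}(\Psi,w,v)\quad(j\neq i).
\end{equation}
\end{prop}

\begin{proof}
The right side of (\ref{gluing}) maps $\D_r$ into $\D_{r/2}$. It therefore has a unique fixed point, which depends holomorphically on $(w,\hat u)$.

Compose $h$ with the power of the Dehn twist about $\gamma_i$ that changes $b_i$ to $n+b_i$, and call the result $h_n$. Put $h'=h_n\phi_{i,s}$. Equation (\ref{gluing}) says that $\Omega$ is a period of $\gamma_i^\tau$, so $-(n+b_i)$ and $T_s$ agree modulo periods. The two pants occur in opposite orders in the definitions of $b_i$ and $T_s$. Hence the restriction of $\rho'(w,\hat u)$ to $W_i$, marked by $h_n$, is $\rho_s(\Psi,w,v)$. This proves property (1) for $h'$. Additivity of shapes gives (\ref{newshapes}), and Proposition \ref{uniform}$(i)$ shows that these functions take values in $\HH$.

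It remains to show that $\rho'(0)$ is a cusp along $h'P$. Attach the block to the convex core of $\rho(0)$ along the two pants of $W_i$. Double the result along all the geodesic pants in its boundary. We obtain the convex core of a geometrically finite manifold without rank-$1$ cusps. In the first half, $\gamma_i$ lies in a rank-$2$ cusp of shape $\Omega(0,0,0)$. Apply Theorem \ref{magid} to this cusp only.

Along the path of cone-manifolds, the restriction of the holonomy to $\pi_1(N)$ lies in $Z_Y$. All our curves other than $h\gamma_i$ remain parabolic, and $|u_i|\leq r/4$. By continuity, the restrictions to $N$ and to the block are $\rho(u_i,0)$ and $\rho_s(u_i,0,0)$. The meridian therefore has complex length $\Omega(u_i,0,0)\sqrt{u_i}$. At the end of the path this is $\pm2\pi i$, so $u_i=\Psi(0,0)$.

The pants along which we doubled are still totally geodesic in the filled manifold \cite{Adams}. They cut off the filled half. This half is obtained from $N$ by a $1/n$ surgery on a curve parallel to $S$, so it is homeomorphic to $N$, with the pants forming $h'P$. Its holonomy $\rho'(0)$ is the required cusp.
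\end{proof}

We call the passage from $\rho$ to $\rho'$ a \emph{step}. After a step, the active shape $b_i'$ has oscillation at most $\frac14$ and imaginary part less than $1$. On the whole chart, each adjacent $\im b_j$ has increased by at least $\frac18$.

\section{Following a Line Through the Charts}\label{lines}

Fix a periodic sequence of indices $i_0,i_1,\dots$, of period $p$, in which consecutive terms are adjacent and every index occurs. Let $L$ be large. It will be chosen last; constants do not depend on it, and $o(\cdot)$ refers to $L\to\infty$.

\begin{defn}
A \emph{disk} in a chart with active index $i$ is a holomorphic graph $u_i=w$, $u_j=g_j(w)$, over $w\in\D_\eta$, such that each $g_j$ has oscillation at most $L^{-10}$ and
\[
g_j=-4\pi^2/\omega_j^2,\qquad \im\omega_j\geq L/3,\qquad|\omega_j|\leq5pL .
\]
We put $t_j(w)=\omega_j(w)-b_j(w,g(w))$, and call $R_j=\im t_j(0)$ the \emph{room} of $\gamma_j$.
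\end{defn}

By (\ref{gluing}), a step with index $j$ is visible on the disk where $t_j=n+T_s$. Our aim is to bring $t_j$ to such a value.

\subsection{Steps with a Fixed Active Index}

Given a disk, a block $s$ and a real number $x\geq x_0$, choose $n$ with $|n+b_i(0)-x|\leq2$, independently of $s$. Here $x_0$ is a large universal constant. Since $f$ is bounded on $[0,2]$, we have $\Omega=x+O(1)$, and Proposition \ref{step} applies. We call this the \emph{step $(s,x)$}.

For $w\in\D_\eta$, let $\psi(w)$ be the unique fixed point of $u\mapsto\Psi(w,g(u))$. Then $g\circ\psi$ defines a disk in the new chart, and $\psi$ is its inclusion in the old disk. In particular $\psi$ is univalent. For $x_0$ large, $\psi(\D_\eta)\subset\D_{\kappa/2}$ and
\begin{equation}\label{psi}
\psi=-\frac{4\pi^2}{x^2}\bigl(1+O(1/x)\bigr),\qquad |\psi'|\asymp\frac{|\partial_+T_s|}{x^3},\qquad t_j^{\rm new}=t_j\circ\psi-H_{s,j}.
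\end{equation}
The middle estimate comes from differentiating (\ref{gluing}). Its constants are universal, because $b_i$ and $T_s$ have oscillation at most $\frac14$ along the old disk.

By the Schwarz lemma, composition with $\psi$ at least halves the oscillation of $t_j$. The same will be true when the active index changes. So the functions $t_j$ have uniformly bounded oscillation on all the disks we construct.

By (\ref{harnack}), for large $L$ each step $(s,x_0)$ with $s\in F$ satisfies $|\psi'|\geq\lambda$, where $\lambda=c\,x_0^{-3}r(F)^{\sigma_0/\sigma}$ and $c$ is universal. Using Proposition \ref{sizes}, we now choose $F$ so that
\begin{equation}\label{gain}
\#F\cdot\lambda^\sigma\geq2 .
\end{equation}
To \emph{branch} is to make all the steps $(s,x_0)$, $s\in F$, producing $\#F$ new disks with inclusions $\psi_s$.

\begin{lem}\label{separate}
For large $L$, the sets $\psi_s(\D_\kappa)$, $s\in F$, are pairwise disjoint.
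\end{lem}

\begin{proof}
Consider first the univalent maps $\psi_s^0=\Psi_s(\cdot,0)$, which also have derivative at least $\lambda$. The point $\psi_s^0(0)$ is the center of the new chart. By Lemma \ref{injective}, its restriction to $W_i$ is a Kleinian surface group. In the marking $h_n$, which is the same for all $s$, the slope $s$ is parabolic and $|u(\infty)|<\eta_1$. Lemma \ref{pivot}$(ii)$ shows that $\psi_s^0(0)\notin\psi_{s'}^0(\D_{\eta_1})$ for $s'\neq s$.

By Koebe's theorems, the sets $\psi_s^0(\D_\kappa)$ are therefore at mutual distance at least $\eta_1\lambda/5$. Since $g=O(L^{-2})$, the Schwarz lemma gives $\psi_s-\psi_s^0=O(L^{-2})$.
\end{proof}

\subsection{Changing the Active Index}

\begin{prop}\label{phase}
Consider a disk with active index $i$. Let $j$ be adjacent to $i$, with $R_j\in[L/2,4L]$, and let $R\in[L/2,4pL]$. For large $L$, there is a finite tree of steps starting from this disk, in which every path from the root to a leaf has the following properties.

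$(i)$ It begins with at least $cL$ branchings.

$(ii)$ It then has $O(\log L)$ unbranched steps, each with inclusion of derivative at least $L^{-C}$.

$(iii)$ It ends in a disk with active index $j$, whose rooms are
\[
R_i'=R+o(L),\qquad R_k'=R_k-\frac{m_{ik}}{m_{ij}}R_j+o(L)\quad(k\neq i,j).
\]
\end{prop}

\begin{proof}
\emph{Setup.} Put $m=m_{ij}$, $t=t_j$ and $w_*=4\pi^2/R^2$. Regard $T_{1/2}$ as the bottom shape for $W_j$. The coordinate $u_i$ is among its boundary variables; let $a$ be its derivative in $u_i$ at the origin. By Lemma \ref{directions}, there is $s_*\in\{\frac12,\frac14\}$ with
\[
c_*=mc_{s_*}+a\neq0 .
\]

The passive coordinates are constant up to $L^{-10}$ on the disk. Freeze them at their values at its center. Let $H_s^*$ be the resulting value of $H_{s,j}$ at $u_\pm=0$. Let $T^*$ be the resulting value of $T_{1/2}$ for $W_j$ at $u_i=u_+=0$.

Let $\delta>0$ be a small constant, chosen below. Put $\epsilon_k=(1-\delta)^k$, and let $k_*=O(\log L)$ be the first $k$ with $\epsilon_k\leq L^{-3}$. After branching we will use a fixed list of blocks: first $\frac12$, then $k_*$ \emph{rounds} $(\frac12,\frac14,\frac12)$, and then $s_*$. At each stage define the error
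\[
E=t(0)-\sum H_s^*-T^*-c_*w_*-n ,
\]
where the sum is over the blocks of the list not yet used, and $n$ is an integer to be chosen. We will make $E=O(L^{-3})$.

\emph{Branching.} Put $e_1=8\pi^2mc_{1/2}$ and $e_2=8\pi^2m(c_{1/2}+c_{1/4})$. By Lemma \ref{directions},
\[
V=\{-\alpha_1e_1-\alpha_2e_2:\alpha_1,\alpha_2>0\}
\]
is a nonempty open cone. Initially $\im E=R_j-O(\log L)$. At any given point of $Z$, a step lowers $\im t$ by an amount between $\frac18$ and a constant. Also $t$ has bounded oscillation.

Branch until $\im E$ first falls below a prescribed constant. This takes between $cL$ and $CL$ steps. Then make the step $(\frac12,\delta^{-1/2})$, and choose $n$ to adjust the real part of $E$. In this way we can place the resulting error $E_0$ within a distance $C_1$ of any prescribed point, where $C_1$ is independent of $\delta$. We prescribe a point whose closed $(C_1+1)$-neighborhood lies in $V$.

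\emph{Steering.} Suppose that a step $(s,x')$ is followed by a step $(\tilde s,x)$, where $s,\tilde s\in\{\frac12,\frac14\}$. Between these steps, (\ref{psi}) gives
\begin{equation}\label{slope}
t'(w)=-mc_s+O\bigl(|w|+x'^{-2}+L^{-2}\bigr)\qquad(|w|\leq\kappa).
\end{equation}
The second step replaces $t(0)$ by $t(w)-H_{\tilde s,j}(w,0,v)$, where $w=\psi(0)$. So if $x,x'\geq c\delta^{-1/2}$ and $L$ is large, it changes $E$ by
\[
4\pi^2m(c_s+c_{\tilde s})x^{-2}+O\bigl(\delta^{1/2}x^{-2}+L^{-10}\bigr).
\]
Each round is preceded by the block $\frac12$. A round with parameters $(x_1,x_2,x_2)$ therefore changes $E$ by $e_1x_1^{-2}+e_2x_2^{-2}$, up to errors of this size.

We claim that the parameters can be chosen so that the error $E_k$ after $k\leq k_*$ rounds satisfies
\[
|E_k-\epsilon_kE_0|\leq\delta\epsilon_k .
\]
Assume this for some $k<k_*$. Then $(E_k-\epsilon_{k+1}E_0)/(\delta\epsilon_k)$ is within distance $1$ of $E_0$, so it lies in a fixed compact subset of $V$. Hence
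\[
\epsilon_{k+1}E_0-E_k=\alpha_1e_1+\alpha_2e_2,\qquad\alpha_1,\alpha_2\asymp\delta\epsilon_k .
\]
Take $x_1=\alpha_1^{-1/2}$ and $x_2=\alpha_2^{-1/2}$. These lie between $c\delta^{-1/2}$ and $L^2$, and
\[
|E_{k+1}-\epsilon_{k+1}E_0|\leq C(\delta^{3/2}\epsilon_k+L^{-10}).
\]
The constants here do not depend on $\delta$. Choosing $\delta$ small and then $L$ large proves the claim.

Finish the list with the step $(s_*,L^2)$. Now $E=O(L^{-3})$. By (\ref{slope}), $t'(w)=-mc_{s_*}+o(1)$ for $|w|\leq1/L$.

\emph{Changing the index.} The branchings have made $\im b_j\geq cL$ on the whole chart. Restrict the chart to $\D_{\eta_2}^d$. Proposition \ref{step} then applies with index $j$, block $\frac12$ and our integer $n$. A point $w$ of our disk lies in the new chart, with active coordinate $w'$, if
\[
G(w,w')=t(w)-n-T_{1/2}\bigl(g_j(w),w',v(w)\bigr)=0 .
\]
Here $v(w)$ denotes the boundary values for $W_j$. We have $G(0,0)=c_*w_*+O(L^{-3})$, and for $|w|,|w'|\leq1/L$,
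\[
\partial_wG=-c_*+o(1),\qquad\partial_{w'}G=-\partial_+T_{1/2}(0)+o(1).
\]
Both limits are nonzero. So for $|w'|<L^{-3}$ there is a holomorphic solution
\[
w=\chi(w')=w_*(1+o(1)),\qquad|\chi'|\asymp1 .
\]

This is a graph over a small disk in the new chart. Make one more step $(\frac12,L^6)$, now with active index $j$. The corresponding $\Psi$ is $O(L^{-12})$, so $\psi$ is still defined on $\D_\eta$, and $|\psi'|\asymp L^{-18}$. We obtain a graph over $\D_\eta$ whose passive coordinate $u_i=\chi\circ\psi$ has oscillation $O(L^{-12})$, with $\omega_i=\sqrt{-1}\,R(1+o(1))$. It is therefore a disk. We count these last two steps as one, with inclusion $\chi\circ\psi:\D_\eta\to\D_{\kappa/2}$. This proves $(i)$ and $(ii)$.

Since $\im b_i$ is bounded, $R_i'=R+o(L)$. For the other rooms, evaluate at a point of the final disk. By Proposition \ref{uniform}$(iii)$, each of the $O(L)$ steps with index $i$ lowers $\im t_k$ by $m_{ik}\im H_s^1+O(L^{-2})$. The total decrease for $k=j$ is $R_j+O(1)$, and the two steps with index $j$ contribute $O(1)$. This proves $(iii)$.
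\end{proof}

We call an application of Proposition \ref{phase} a \emph{phase}.

\begin{lem}\label{forever}
For large $L$, there is a nonempty open set of lines $\{u_j=\text{\rm const},\ j\neq i_0\}$ in the initial chart with the following property. Each contains a disk from which phases with active indices $i_0,i_1,\dots$ can be continued forever, along every branch.
\end{lem}

\begin{proof}
We must keep the rooms in the permitted range. At the start of phase $k$, for $j\neq i_k$, let $e(j)$ be the first $e\geq k$ with $i_{e+1}=j$. Define a \emph{plan} $(\ell_e)_{e\geq k}$ by the equations
\begin{equation}\label{plan}
R_j=\sum_{e=k}^{e(j)}m_{i_ej}\,\ell_e\qquad(j\neq i_k),
\end{equation}
and by $\ell_e=L$ whenever $e$ is not one of the $e(j)$. The system is triangular with nonzero diagonal, so it has a unique solution. Up to shifting indices, only $p$ different systems occur.

For $k=0$, let $R_j^0$ be the right side of (\ref{plan}) when every $\ell_e$ equals $L$. Take any line $u_j=-4\pi^2/\omega_j^2$ with $|\omega_j-\sqrt{-1}\,R_j^0|<1$. A first step $(\frac12,L^6)$ gives a disk in this line, whose plan is $L+O(1)$ in each term.

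Suppose that the plan at the start of phase $k$ takes values in $[L/2,2L]$. The room of $j=i_{k+1}$ is $m_{i_kj}\ell_k$, so Proposition \ref{phase} applies. Let $e'>k$ be the first index with $i_{e'+1}=i_k$, and prescribe
\[
R=\sum_{e=k+1}^{e'}m_{i_ei_k}\ell_e .
\]
By part $(iii)$, the old plan satisfies the equations for phase $k+1$ up to $o(L)$. So the new plan differs from it by $o(L)$ in each term. Terms with $e\geq k+p$ equal $L$, so each term is revised at most $p$ times. Hence all terms of all plans are $L+o(L)$, uniformly, and the induction continues.
\end{proof}

\section{The Boundary of $AH(N)$ is a Fractal}\label{proofs}

Let $\mathcal H^\sigma$ denote Hausdorff measure, and let $\mathcal C\subset Z$ be the closure of the set of centers of charts.

\begin{prop}\label{slices}
Every line in Lemma \ref{forever} meets $\mathcal C$ in a set of positive $\mathcal H^\sigma$-measure.
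\end{prop}

\begin{proof}
The line carries an infinite tree of disks. For a vertex $\nu$, let $\varphi_\nu:\D_\eta\to\C$ be the composition of the inclusions leading to it. The compact sets $\varphi_\nu(\overline{\D}_{\kappa/2})$ are nested along branches and shrink to points. Let $\Lambda$ be the set of these points.

We first show that $\Lambda\subset\mathcal C$. In $p$ consecutive phases every coordinate is replaced in some step. By Proposition \ref{step}, the transition map across these phases sends $\Delta_{i_0}$ into $\frac12\Delta_{i_0}$. Such maps uniformly contract the Kobayashi metric. So the charts along a branch shrink to a single point of $Z$. This point is both the corresponding point of $\Lambda$ and the limit of the centers.

Let $\mu$ be the probability measure on $\Lambda$ that splits equally at each branching. Suppose that $\nu$ is reached after $n$ branchings. By Proposition \ref{phase}, at most $n/(cL)$ unbranched stretches have begun before $\nu$, and each contributes a factor at least $e^{-C\log^2L}$ to the derivative. By (\ref{gain}), for large $L$,
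\[
|\varphi_\nu'(0)|^\sigma\ \geq\ c_L\,\lambda^{\sigma n}e^{-Cn(\log^2L)/L}\ \geq\ c_L(\#F)^{-n},
\]
where $c_L>0$ accounts for the first step. The mass of the part of $\Lambda$ below $\nu$ is $(\#F)^{-n}$.

Now fix $L$. Given $z\in\Lambda$ and a small $r>0$, let $\nu$ be the last vertex on the branch of $z$ with $B(z,r)\subset\varphi_\nu(\D_\kappa)$. By Lemma \ref{separate}, this ball meets only the part of $\Lambda$ below $\nu$. Koebe's theorem at the next vertex, with the lower bound on the derivative of a single inclusion, gives $|\varphi_\nu'(0)|\leq Cr$. Hence $\mu(B(z,r))\leq Cr^\sigma$, and so $\mathcal H^\sigma(\Lambda)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The center of a chart lies in $AH(N)$ and is a limit of representations with an elliptic element. Therefore $\mathcal C\subset\partial AH(N)$.

Use the coordinates $(u,Y)$ of Lemma \ref{coordinates}. The initial chart depends continuously on $Y$, so the same $\eta_2$ and $L$ work for all nearby $Y$. Proposition \ref{slices} then gives a family of parallel complex lines, indexed by an open subset of $\C^{D-1}$, each meeting $\partial AH(N)$ in positive $\mathcal H^\sigma$-measure. By the slicing inequality \cite[Theorem 7.7]{Mattila},
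\[
\mathcal H^{2D-2+\sigma}(\partial AH(N))>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{bers}]
Take $N=S\times I$, and let $Y$ be the base surface. The centers of charts are maximal cusps, which lie in the Bers boundary \cite{Abikoff}. The neighborhood $Z$ can be taken arbitrarily small. Proposition \ref{slices} and the slicing inequality therefore give dimension at least $2d-2+\sigma$ in every neighborhood of a cusp $\rho_0$ of the type used in Section \ref{charts}.

It remains to see that such cusps are dense. By McMullen's theorem \cite{McC}, maximal cusps are dense in the Bers boundary. Take one, along a pants decomposition $P_0$. Choose $P$ of our type with no curve in common with $P_0$. Attach the convex core of the surface group with $P_0$ parabolic on the bottom and $P$ on the top, and double along the pants of $P$. Perform $1/n$ filling on the curves of $P_0$ in the first half.

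As in Proposition \ref{step}, this gives the cusp along the image of $P$ under an $n$-fold multitwist about $P_0$, which is again of our type. By \cite[Corollary 4.13]{Magid}, the filling maps have biLipschitz constants tending to $1$ away from the filled cusps. So these cusps converge to the given one as $n\to\infty$.
\end{proof}

\end{document}
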